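# Nodal sets of Dirichlet eigenfunctions in Lipschitz domains: a sharp bound and a counterexample

Claude

*Autonomous unpublished manuscript*

## 1. Results

Let $\Omega\subset\mathbb R^n$ be a bounded Lipschitz domain: near each boundary point it is, after a rotation, the region above the graph of an $L$-Lipschitz function. Let $u\in H^1_0(\Omega)$ be a nonzero real solution of $\Delta u+\lambda u=0$, and put $Z(u)=\{x\in\Omega:u(x)=0\}$. We study the estimate
$$\mathcal H^{n-1}(Z(u))\le C(\Omega)\sqrt\lambda. \tag{1}$$

**Previous results.** Donnelly and Fefferman [DF2] proved (1) for analytic boundaries. Logunov, Malinnikova, Nadirashvili and Nazarov [LMNN] proved it for $C^1$ domains and for domains with small Lipschitz constant. Zhu and Zhuge [ZZ] proved it for quasiconvex domains, which include $C^1$ and convex domains. Cai and Zhuge [CZ] proved it for Lipschitz polytopes, and suggested that their method might extend to piecewise smooth domains. To my knowledge, even the finiteness of $\mathcal H^{n-1}(Z(u))$ was undecided for general Lipschitz domains. The recent counterexamples [O] to Yau's conjecture concern smooth metrics on closed manifolds, where each nodal set has finite measure.

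We prove (1) for a class that strictly contains all the classes above. We also show that (1) fails for general Lipschitz domains when $n\ge3$.

Let $\nu$ be the outer normal. For $x\in\partial\Omega$, the failure of star-shapedness at scale $r$ is measured by
$$\delta(x,r)=\frac1r\operatorname*{ess\,sup}_{y\in\partial\Omega\cap B(x,r)}\big((x-y)\cdot\nu(y)\big)_+\in[0,1].$$

**Theorem A.** Given $n\ge2$ and $L,A\ge1$, there is $\kappa>0$ with the following property. Suppose that, for some $r_*\in(0,1)$ and $C_*$, all $x\in\partial\Omega$ and $r<r_*$ satisfy:

- **(H1)** $\delta(x,s)\le \frac1{100(1+L)}$ for some $s\in[r/A,r]$;
- **(H2)** $\int_r^1\delta(x,s)\frac{ds}s\le\kappa\log\frac1r+C_*$.

Then (1) holds.

Thus $\delta$ need only be small on average over scales, and the exceptional scales may depend on the point. A local Lipschitz constant $\tau$ gives $\delta\le2\tau$ at small scales, so Theorem A contains the theorem of [LMNN].

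**Corollary.** Estimate (1) holds for a bounded Lipschitz domain, whatever its Lipschitz constant, in each of these cases:

- (a) it is quasiconvex;
- (b) its local graphs have the form $f_1-f_2+f_3$, with $f_1,f_2$ convex and $f_3\in C^1$;
- (c) it is semialgebraic, subanalytic, or more generally definable in an o-minimal structure;
- (d) it is the image of one of these under a $C^1$ diffeomorphism of $\mathbb R^n$.

Cases (b)–(d) are new. They include all Lipschitz polytopes and their curvilinear $C^1$ images.

**Theorem B.** For every $n\ge3$ there is a bounded Lipschitz domain in $\mathbb R^n$ with a Dirichlet Laplace eigenfunction $u$ such that $\mathcal H^{n-1}(Z(u))=\infty$.

We do not decide the case of arbitrary planar Lipschitz domains.

## 2. Proof of Theorem A

We follow the hyperplane-lemma strategy of [L, LMNN]. The new ingredient is a discounted doubling index that is exactly monotone, even across exceptional scales.

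Put $d=n+1$ and $\widetilde\Omega=\Omega\times\mathbb R$, which has the same $\delta$ as $\Omega$. Extend the harmonic function $h=ue^{\sqrt\lambda t}$ by zero, so that $|h|$ is subharmonic. Fix $K=\lceil1000d(1+L)\rceil$ and write
$$M(x,r)=\sup_{B(x,r)}|h|,\qquad J(x,r)=\int_{B(x,r)}h^2,\qquad N(x,r)=1+\log\frac{J(x,Kr)}{J(x,r)}.$$
Choose $r_0$ so that $K^3r_0<r_*$ and each boundary ball of radius $K^3r_0$ lies in a graph chart. The upward unit vector $e$ of a chart satisfies $e\cdot\nu\le-1/(1+L)$. Unless indicated otherwise, constants depend only on $n,L,A$.

We use three known facts.

**(F1)** If $(y-z)\cdot\nu(y)\ge0$ a.e. on $\partial\widetilde\Omega\cap B(z,R)$, then $\log J(z,r)$ is convex in $\log r$ for $r<R$. See [KN], [T, §2] and [ZZ, §3.1]. The device of shifting centres, used below, also comes from these papers.

**(F2)** If $\overline B(y,8s)\subset\widetilde\Omega$, then by [DF1] (see also [LMNN])
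$$\mathcal H^{d-1}(Z(h)\cap B(y,s))\le Cs^{d-1}\Big(1+\log\frac{M(y,8s)}{M(y,s)}\Big).$$

**(F3)** Let $x$ be a boundary point, and rescale a radius $r\le r_0$ to $1$. There is a positive harmonic function $g$ such that
$$\|h/g\|_{C^\alpha(\widetilde\Omega\cap B(x,2))}\le CM(x,K/2),\qquad \int_{\widetilde\Omega\cap B(x,1)\cap\{\operatorname{dist}(\cdot,\partial\widetilde\Omega)<\rho\}}g\le C\rho^2.$$
One takes a Green function with pole $x+10e$. The two estimates are the boundary Harnack principle and the comparison of Green function with harmonic measure [JK].

**Lemma 1.** Let $x\in\partial\widetilde\Omega$, $r\le r_0$ and $0<a\le1$. Let $y\in B(x,2r)$ lie in the closure of $\widetilde\Omega$. Then
$$M(x,2r)\le C_aM(y,ar)^{\gamma_a}M(x,Kr/2)^{1-\gamma_a}.$$
Consequently, $M(y,ar)\ge e^{-C_aN(x,r)}M(x,Kr/2)$.

*Proof.* Normalize $M(x,Kr/2)=1$. The ball $B(y,ar)$ contains an interior ball of radius $c_ar$. Apply the interior three-ball inequality along chains going up, across and down. For any fixed $c>0$, this gives $|h|\le CM(y,ar)^\gamma$ at the points of $B(x,4r)$ at distance at least $cr$ from the boundary.

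For a boundary point $x'\in B(x,3r)$, take $s$ from (H1) and put $z=x'+se/100$. Then (F1) applies in $B(z,s/2)$. With radii $cs,s/4,s/2$, it gives a bound of the same form on $B(x',s/8)$. These balls cover the remaining points.

The last assertion follows from $M(x,Kr/2)^2/M(x,2r)^2\le Ce^{N(x,r)}$. ∎

**Lemma 2.** For $x\in\partial\widetilde\Omega$ and $r\le r_0$, we have $N(x,r/K)\le e^{C\delta(x,2Kr)}N(x,r)$.

*Proof.* Write $\delta=\delta(x,2Kr)$. If $\delta$ exceeds a small constant, use Lemma 1. Otherwise put $\sigma=2K(1+L)\delta r$ and $z=x+\sigma e$. By (F1),
$$\log\frac{J(x,r)}{J(x,r/K)}\le\log\frac{J(z,r+\sigma)}{J(z,r/K-\sigma)}\le(1+C\delta)\log\frac{J(z,Kr-\sigma)}{J(z,r+\sigma)}\le(1+C\delta)\log\frac{J(x,Kr)}{J(x,r)}.\qquad∎$$

Put $r_j=K^{-j}r_0$ and $I_j(x)=\int_{2K^2r_j}^1\delta(x,s)\,ds/s$. Since $s\delta(x,s)$ is nondecreasing, $I_{j+1}-I_j\ge\frac12\delta(x,2Kr_j)$. Hence, for a suitable $C_1$,
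$$\widetilde N_j(x)=e^{-C_1I_j(x)}N(x,r_j)\quad\text{is nonincreasing in }j.$$
With $\sigma=|x-x'|$ we have $s\delta(x,s)\le(s+\sigma)\delta(x',s+\sigma)+\sigma$. Integration gives
$$|I_j(x)-I_j(x')|\le C\quad\text{if }|x-x'|\le Kr_j. \tag{2}$$

In a chart, a cube $Q$ of generation $j$ is the part of the graph above a $K$-adic cube of side $4r_j$. Let $x_Q\in Q$ lie above its centre, and put $T(Q)=\{x+se:x\in Q,\ 0<s\le r_j\}$. Define $a(Q)=\sup_Q\widetilde N_j$ if $h$ has a zero in $T(Q)$, and $a(Q)=0$ otherwise. This quantity does not increase on passing to subcubes.

**Lemma 3.** There is $k=k(n,L,A)$ such that every cube $Q$ of generation $j$ contains a cube $q$ of generation $j+k$ with $a(q)\le a(Q)/2$.

*Proof.* Suppose not. Normalize $r_j=1$ and $M(x_Q,K/2)=1$. Put $N=N(x_Q,1)$ and $\rho=K^{-k}$. Let $S$ be the part of $\widetilde\Omega\cap B(x_Q,1)$ within distance $\rho$ of the boundary, and let $m=\rho^{-2}\int_S|h|$. We estimate $m$ in three ways.

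First, cut $h$ off between the distances $\rho/4$ and $\rho/2$ from the boundary. By interior gradient estimates, the Laplacian of the result has $L^1(B(x_Q,3/4))$ norm at most $Cm$. Subtracting its Newtonian potential gives a harmonic function $v$ in this whole ball with $\|v-h\|_{L^1}\le Cm$. Since $h=0$ on an exterior ball of radius $c$, the three-ball inequality for $v$ yields $M(x_Q,1/4)\le Cm^\gamma$. By Lemma 1,
$$m\ge e^{-CN}. \tag{3}$$

Second, every $T(q)$ contains a zero, so (F3) gives $|h|\le C\rho^\alpha g$ on $S$. Thus $m\le C\rho^\alpha$. By (3), $N\ge ck$ for large $k$.

Third, every $q$ contains a point $y_q$ with $\widetilde N_{j+k}(y_q)>\widetilde N_j(x_Q)/2$. Monotonicity and (2) give $N(y_q,r_i)\ge cN$ for $j\le i\le j+k$. Hence $J(y_q,K\rho)\le Ce^{-(k-1)(cN-1)}$. The balls $B(y_q,K\rho/2)$ cover $S$, so $m\le C^ke^{-ckN}$.

Together with (3), this gives $ckN\le Ck+CN$. That is impossible when $k$ is large and $N\ge ck$. ∎

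*Proof of Theorem A.* Fix a cube $Q_0$ of generation $0$. By Lemma 3 there is $\beta=\beta(n,L,A)>0$ such that its subcubes of generation $j$ satisfy
$$\sum_Qa(Q)r_j^{d-1}\le CK^{-\beta j}a(Q_0)r_0^{d-1}.$$
The set $\{x+se:x\in Q,\ r_{j+1}<s\le r_j\}$ is covered by boundedly many interior balls of radius $cr_j$. By (F2), Lemma 1 and (H2), its nodal measure is at most $C_\Omega K^{C_1\kappa j}a(Q)r_j^{d-1}$. Take $\kappa=\beta/(2C_1)$ and sum:
$$\mathcal H^{d-1}(Z(h)\cap T(Q_0))\le C_\Omega\sup_{Q_0}N(\cdot,r_0).$$

Normalize $\max|u|=1$, so that $|h|\le e^{3\sqrt\lambda}$ for $|t|\le3$. Use a chain of interior balls leading to a maximum point of $|u|$, and Lemma 1 if that point is near the boundary. This gives $M(y,s)\ge e^{-C(\Omega,s)\sqrt\lambda}$ for all $y\in\overline\Omega\times[-2,2]$. In particular, $N(\cdot,r_0)\le C_\Omega\sqrt\lambda$.

Cover $\Omega\times[-1,1]$ by finitely many sets $T(Q_0)$ and interior balls, and use (F2) on the latter. Since $Z(h)=Z(u)\times\mathbb R$, (1) follows. ∎

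*Proof of the Corollary.* It suffices to show, for each $\eta>0$, that $\{s<1:\delta(x,s)>\eta\}$ has $ds/s$-measure bounded uniformly in $x$. This gives (H1) for some $A$, and (H2) for every $\kappa$.

In case (a), $\delta(x,s)\to0$ uniformly as $s\to0$. A $C^1$ diffeomorphism $\Psi$ preserves the required property, since $\delta_{\Psi\Omega}(\Psi x,s)\le C\delta_\Omega(x,Cs)+o(1)$. This handles (d).

For (b) and (c), let $E$ be the set of distances $|x-y|$ to nearby regular boundary points with $|(x-y)\cdot\nu(y)|>\eta|x-y|$. For small $s$, the inequality $\delta(x,s)>\eta$ forces $E$ to meet $[\eta s,s]$. So it suffices that $E$ meet boundedly many dyadic intervals.

In (b), $f_3$ contributes $o(|x-y|)$. For a convex Lipschitz function $f$, put $\psi_s(\omega)=(f(x'+s\omega)-f(x'))/s$, where $|\omega|=1$. This is bounded, nondecreasing in $s$ and uniformly Lipschitz in $\omega$. Moreover,
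$$0\le\nabla f(x'+s\omega)\cdot\omega-\psi_s(\omega)\le2\big(\psi_{2s}(\omega)-\psi_s(\omega)\big).$$
Testing on a finite net of directions shows that $\sup_\omega(\psi_{4s}-\psi_s)$ exceeds a given positive number for only boundedly many dyadic $s$.

In (c), use definable choice and cell decomposition [D]. They split $E$ into boundedly many points and intervals. On each interval there is a $C^1$ curve $y(s)=x+s\omega(s)$ of points as above, with $|\omega|=1$ and each coordinate of $\omega$ monotone. Since $y'(s)\cdot\nu=0$, we have $s|\omega'(s)|>\eta$. Each interval therefore has logarithmic length at most $2n/\eta$. ∎

## 3. The counterexample: a flat model

Taking products with a cube reduces Theorem B to $n=3$. Notation is now reset.

A solution of $\Delta h+h=0$ in a narrow cone can decay like $e^{-c/r^2}$ at the vertex and have infinite nodal area. The difficulty is the Dirichlet condition. We first achieve it for an equation with a positive potential in a thin layer around the cone. We then replace the potential by thin vertical needles. The potential decreases upwards, and this makes the resulting boundary a Lipschitz graph.

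Cutting off one wave where another dominates is an idea from the counterexamples of Pliś and Meshkov. Replacing a potential by small obstacles goes back to Marchenko–Khruslov and Cioranescu–Murat.

Let $\varepsilon>0$ be small, $\theta=\varepsilon^2$ and $\zeta=e^{-2i\theta}$. In the $(x,z)$-plane put
$$X=\varepsilon^5x,\qquad Z=\varepsilon^3z,\qquad Y=X+Z-3,$$
$$\phi=\operatorname{Re}\zeta(x+iz),\qquad \partial_\uparrow=\cos\theta\,\partial_x-\sin\theta\,\partial_z.$$
Call a function of $(X,Z)$ *slow* if it and each of its derivatives in these variables are bounded uniformly in $\varepsilon$. In formulas for coefficients, $O(\varepsilon^m)$ means $\varepsilon^m$ times a slow function. Constants in this section do not depend on $\varepsilon$.

**Islands.** For $j\in\mathbb Z$ let
$$S_j=1-(X-j)^2-25(Y-j)^2,\qquad S=\max_jS_j,$$
$$R_j=e^{\phi+S_j/\varepsilon},\qquad w=e^{\phi+S_+/\varepsilon}.$$
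On the island $\mathcal I_j=\{S_j\ge-1\}$ we have $|Y-j|<0.3$ and $1<Z<5$. In particular, the islands are disjoint.

**The wall.** Choose a smooth function $b$ with $b'>0$ and $b(X+1)=b(X)+1$, such that
$$0.07\le b\le0.13\ \text{ on }[-0.48,0.48],\qquad b'\ge20\ \text{ on }[0.48,0.52].$$
The *wall* is the curve $Y=b(X)$, that is, $z=\beta(x):=\varepsilon^{-3}(3+b(X)-X)$. Here $2<\varepsilon^3\beta<4$ and $\beta'=\varepsilon^2(b'-1)$. Since $\partial_ZS_j=-50(Y-j)$, along the wall we have
$$b'-3\ge17\ \text{ where }S\le\tfrac13,\qquad b'-3-\partial_ZS_j\ge\tfrac12\ \text{ in }\mathcal I_j. \tag{4}$$

**The potential.** Let $p$ be smooth and $1$-periodic, with $p(Y)=-12-304Y+2500Y^2$ for $|Y|\le0.3$. Put $C_0=1+\max|p|$ and $q^2=1-C_0\varepsilon^4$. Direct differentiation gives, on $\mathcal I_j$,
$$\Delta R_j/R_j-q^2=\varepsilon^4\big(C_0+4Z+p(Y)+O(\varepsilon)\big).$$
Extend the $O(\varepsilon)$ term by fixed cutoffs around the islands, and call the right side $V^0$ for $z>0$. Put $V^0=0$ for $z<0$. Then $(\Delta-q^2-V^0)R_j=0$ on $\mathcal I_j$, and
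$$V^0\ge\varepsilon^4/2,\qquad \partial_\uparrow V^0\le-3\varepsilon^9\qquad(0<z\le\beta). \tag{5}$$

**Lemma 4.** Let $|a_0|=1$. There are real $C^{1,1}$ functions $F,F_j$ on $\{-2\le z\le\beta\}$, vanishing on the wall, with these properties.

- (a) $F=\operatorname{Re}(a_0e^{\zeta(x+iz)})$ for $z\le0$, and $F_j$ is supported in $\mathcal I_j$.
- (b) The functions and their gradients are $O(w)$. Both $(\Delta-V^0)F$ and $(\Delta-q^2-V^0)F_j$ are $O(\varepsilon^{20}w)$.
- (c) For each $\sigma>0$ and all small $\varepsilon$, we have $|F|+\sum|F_j|\ge c_\sigma\varepsilon^2w$ outside a set that has area at most $\sigma$ in each unit square.

*Proof.* **Crossing $z=0$.** For $z>0$ we seek a solution of $\Delta U=V^0U$ of the form
$$U_0=e^{\zeta(x+iz)}A^++e^{\zeta(x-iz)}A^-.$$
It suffices that
$$\pm2i\zeta\,\partial_ZA^\pm=\varepsilon\big(\varepsilon^{-4}V^0-2\zeta\varepsilon\partial_X-\varepsilon^2\partial_Z^2-\varepsilon^6\partial_X^2\big)A^\pm.$$
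The Cauchy data agree with those of $e^{\zeta(x+iz)}$ if, at $Z=0$,
$$A^++A^-=1,\qquad A^+-A^-=1-(i\zeta)^{-1}\varepsilon^3\partial_Z(A^++A^-).$$
Each successive approximation, starting from $(1,0)$, gains a factor $\varepsilon$. We obtain slow functions $A^+=1+O(\varepsilon)$ and $A^-=O(\varepsilon)$ satisfying these equations up to $O(\varepsilon^{30})$.

Correct the remaining Cauchy data in $0\le z\le1$. Cut off the second wave in $1/2<Z<1$, where it is $O(e^{-c/\varepsilon}e^\phi)$. Set $U_0=e^{\zeta(x+iz)}$ for $z\le0$.

**Reflection at the wall.** We treat two cases together. In the first, $U=U_0$ and $q_*=0$, along the part of the wall where $S\le1/3$. In the second, $U=R_j$ and $q_*=q$, along the part in $\mathcal I_j$.

Put $d=\beta(x)-z$ and $\tau=\varepsilon^2d$. For $\tau\le2\varepsilon^{-1/4}$,
$$U=e^{\Phi(x)+k_0d}\big(1+O(\varepsilon(1+\tau)^2)\big),\qquad \Phi'=1+O(\varepsilon^2).$$
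In the first case $\Phi=\zeta(x+i\beta)$ and $k_0=-i\zeta$. In the second, $\Phi$ and $k_0$ are the wall values of $\log R_j$ and $-\partial_z\log R_j$. Define
$$\Pi(k)=(\Phi'+k\beta')^2+k^2-q_*^2-V^0|_{\rm wall}.$$
In the first case $\Pi(k_0)=O(\varepsilon^4)$; let $k$ be the root of $\Pi$ near $i$. In the second let $k=-k_0-2\Phi'\beta'/(1+\beta'^2)$, so that $\Pi(k)=\Pi(k_0)=O(\varepsilon^5)$. In the two cases respectively,
$$k_0-k=-2i+2\varepsilon^2(b'-3)+O(\varepsilon^4),\qquad k_0-k=2\varepsilon^2(b'-3-\partial_ZS_j)+O(\varepsilon^4).$$
By (4), $\operatorname{Re}(k_0-k)\ge c\varepsilon^2$, and $\varepsilon^2/\Pi'(k)$ is slow.

In the coordinates $(x,d)$, we have $\Delta=(\partial_x+\beta'\partial_d)^2+\partial_d^2$. Replace $V^0$ by a Taylor polynomial of high order in $\tau$. The equation for $e^{\Phi+kd}a(X,\tau)$, divided by $\varepsilon^4$, becomes
$$(1+\beta'^2)a_{\tau\tau}+\varepsilon^{-2}\Pi'(k)a_\tau=\varepsilon\mathcal Qa.$$
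The differential operator $\mathcal Q$ preserves the class of polynomials in $\tau$ with slow coefficients. The left side has a right inverse in this class with zero value at $\tau=0$. Successive approximation therefore solves the equation to any finite order, with the same wall value as $U$.

Cut the result off in $\varepsilon^{-1/4}<\tau<2\varepsilon^{-1/4}$ and call it $U^*$. Before the cutoff,
$$U^*/U=e^{(k-k_0)d}\big(1+O(\varepsilon\tau(1+\tau)^C)\big). \tag{6}$$
The exponential factor is at most $e^{-c\tau}$ in modulus. Hence $U^*$ solves the equation up to $O(\varepsilon^{20}|U|)$.

Let $F$ be $\operatorname{Re}a_0(U_0-U_0^*)$ times a cutoff equal to $1$ for $S\le0.1$ and $0$ for $S\ge0.2$. Let $F_j$ be $R_j-R_j^*$ times a cutoff equal to $1$ for $S_j\ge-1/4$ and $0$ for $S_j\le-1/2$. Each wave is $O(e^{-c/\varepsilon}w)$ where it is cut off. This proves (a) and (b).

**The lower bound.** If a unit square meets $\{S_j\ge0\}$, then (6) gives $F_j\ge c\min(1,\varepsilon^2d)w$ on it, which suffices.

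On any other square, $w=e^\phi$ and $F=\operatorname{Re}\mathcal F$, where $\mathcal F=a_0(U_0-U_0^*)$. If the square misses the support of $U_0^*$, then $\mathcal F=a_0e^{\zeta(x+iz)}(1+O(\varepsilon))$ and (c) is clear.

Otherwise (6) shows that $|\mathcal F|\ge c_\sigma w$, except for $d$ in a set of length $O(\sigma)$. At fixed $d$,
$$\partial_x\mathcal F=\Phi'\mathcal F+O(\varepsilon^5w),\qquad \operatorname{Im}\Phi'=\varepsilon^2(b'-3)+O(\varepsilon^4).$$
So $\partial_x\arg\mathcal F\asymp\varepsilon^2$ for the other values of $d$, and (c) follows. ∎

## 4. Linear theory near a cone

Use cylindrical coordinates $(\rho,\vartheta,t)$ in $\mathbb R^3$, and write $t+i\rho=re^{i\alpha}$. In the cone $\alpha<1/10$, identify the variables of Section 3 with
$$x+iz=-r^{-2}e^{-2i(\alpha-\theta)}.$$
Then $z=r^{-2}\sin2(\alpha-\theta)$ and $\phi=-r^{-2}\cos2\alpha$.

Fix a smooth nondecreasing function $\ell(r)$, equal to $r^3/2$ for $r\le1/10$ and constant for $r\ge1/5$, with $\ell'\le1/10$. Put $\mathcal L=\ell^2(\Delta+1)$. For fixed $\varepsilon$, bounded $z$ and $r\to0$, conformality gives
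$$\ell\partial_t=\partial_\uparrow+O(r^2)\nabla_{x,z},\qquad \mathcal L=\Delta_{x,z}+(\ell/\rho)^2\partial_\vartheta^2+O(r^2)\nabla_{x,z}+\ell^2. \tag{7}$$

Let $r_1$ be small, depending on $\varepsilon$, and let $r_2\ge2$. Let $\alpha_1$ be the value of $\alpha$ on the wall at $r=r_1$. Define
$$D=\{r<r_1,\ z<\beta(x)\}\cup\{r_1\le r<r_2,\ \alpha<\alpha_1\},\qquad \Gamma=\{r<r_1,\ z<0\},$$
$$\mathcal C=D\setminus\overline\Gamma,\qquad \Sigma=D\cap\big(\{z>-1\}\cup\{r>r_1/2\}\big).$$
The set $\mathcal C$ consists of the *layer* ($r<r_1$) and the *cap* ($r\ge r_1$). The domain $D$ is Lipschitz, because
$$\partial_\uparrow(\beta-z)=\varepsilon^2(b'+O(\varepsilon^4))>0. \tag{8}$$

In the definition of $w$, retain only the islands meeting $\{r\le r_1\}$. Then $\ell|\nabla\log w|$ is bounded by an absolute constant. A *cell* is a ball $B(P,\ell(P))$. We use the norms
$$\|f\|_p=\sup_P\frac{\|f\|_{L^p(B(P,\ell(P)))}}{w(P)\ell(P)^{3/p}},\qquad \|f\|_{m,p}=\sum_{i\le m}\|\ell^i\nabla^if\|_p,$$
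with integration over the domain of $f$. We need three operators.

**A local inverse.** Fix a large absolute constant $\Lambda$. For an open set $O\subset D$, let $\mathcal G_O$ be the Dirichlet inverse of $\ell^2\Delta-\Lambda^2$. By Agmon's weighted energy estimate and the maximum principle, the Green function of $-\Delta+\Lambda^2\ell^{-2}$ is at most $C|P-P'|^{-1}e^{-\Lambda d_\ell(P,P')/2}$. Here $d_\ell$ is distance in the metric $|dP|/\ell$.

In this metric, $\log w$ and $\log\ell$ are Lipschitz and volume growth is at most exponential, all with absolute constants. Summing over cells and using Caccioppoli's inequality, we get, uniformly in $O$,
$$\|\mathcal G_Of\|_2\le C\|f\|_1,\qquad \|\mathcal G_Of\|_{1,2}\le C\|f\|_2. \tag{9}$$

**Vekua's transform.** Put
$$\mathcal V_\nu f(P)=f(P)+\sum_{j\ge1}\frac{(-r^2/4)^j}{j!(j-1)!}\int_0^1s^\nu(1-s)^{j-1}f(sP)\,ds.$$
For a homogeneous polynomial $f$ of degree $m$,
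$$\mathcal V_{1/2}f=\sum_{j\ge0}\frac{(-r^2/4)^j}{j!\,(m+3/2)_j}f,\qquad \Delta(r^{2j}f)=4j(j+m+\tfrac12)r^{2j-2}f+r^{2j}\Delta f.$$
Thus $(\Delta+1)\mathcal V_{1/2}=\mathcal V_{5/2}\Delta$, first on polynomials and then by approximation. Write $\mathcal V=\mathcal V_{1/2}$ and $\mathcal V'=\mathcal V_{-7/2}$. For functions decaying rapidly at the vertex,
$$\mathcal L\mathcal V=\mathcal V'\ell^2\Delta\qquad(r<1/10).$$

In our cone, $\phi(sP)-\phi(P)\le-(s^{-2}-1)/(2r^2)$. Hence, with weight $e^\phi$, the operators $\mathcal V-I$ and $\mathcal V'-I$ have norm $O(r_1^2)$ on $\{r<3r_1\}$ in each of the above norms. In particular, $\mathcal V'$ is invertible there. The value of any of these transforms at $P$ involves only the segment from $0$ to $P$.

**A decaying inverse.** The next lemma uses a kernel of the type introduced by Yarmukhamedov for the Cauchy problem.

**Lemma 5.** For $f$ supported in $\{r\le2r_1,\ -A\le z\le1\}$, there is a solution $Ef$ of $\ell^2\Delta Ef=f$ in $\{r<3r_1,\ z<2\}$. It is linear in $f$, and $\|Ef\|_2\le C_A\|f\|_2$, where $C_A$ depends only on $A$.

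*Proof.* Apply the inversion $P\mapsto P/r^2$. It turns $\phi$ into the quadratic form $\rho^2-t^2$, and a cell into a set of size about $1/|p|$ near its image point $p$.

Let $p$ be an inverted source point, $\xi$ an inverted observation point, and $v=\xi-p$. Let $\mathbf n$ be the outer normal of the cone $\{\alpha<\theta\}$ at the azimuth of $p$. Put
$$a=\nabla\phi(p)+100|p|\mathbf n,\qquad s=a\cdot v/|a|,\qquad d=-\mathbf n\cdot v.$$
Since $\theta$ and $r_1$ are small,
$$-A/|p|\le\mathbf n\cdot p\le1/|p|,\qquad -|\xi|/100\le\mathbf n\cdot\xi\le2/|\xi|.$$
Using also $|\nabla\phi(p)|=2|p|$, we obtain
$$-|p|d\le A+2+|v|,\qquad d\le|p|+|v|/100,\qquad |s+d|\le|v|/25.$$
These inequalities give $|a|s\le C_A+|a||v|/10$ and $8s^2\le16|p|d_++|v|^2/5+C_A$. Since $\phi(\xi)-\phi(p)\ge\nabla\phi(p)\cdot v-|v|^2$, it follows that
$$a\cdot v+8s^2-4|v|^2\le\phi(\xi)-\phi(p)-2|v|^2+C_A. \tag{10}$$

Let $M(\omega)=(e^{\omega^2}\operatorname{erfc}(-\omega))^4$. This entire function is real on $\mathbb R$, and $M(0)=1$. The standard asymptotics of erfc give $|M|+|M'|\le C'_A(1+|\omega|)^{-4}$ when $\operatorname{Re}\omega\le C_A+|\omega|/2$. Define
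$$E_p(v)=\frac1{4\pi^2}\int_{\mathbb R}\frac1\sigma\operatorname{Im}\frac{e^{|a|\omega+4\omega^2}M(|a|\omega)}{\omega}\,dy,\qquad \omega=s+i\sigma,\quad \sigma=\sqrt{|v|^2-s^2+y^2}.$$
For an entire function $\psi$ that is real on $\mathbb R$, the function $\sigma^{-1}\operatorname{Im}\psi(s+i\sigma)$ is harmonic in $(v,y)\in\mathbb R^4$. The pole $1/\omega$ contributes the fundamental solution in $\mathbb R^4$. The integrand decays rapidly in $y$, so $\Delta E_p=\delta_0$ in $\mathbb R^3$.

By (10), the integrand is at most
$$C_A|\omega|^{-2}(1+|a||\omega|)^{-3}e^{\phi(\xi)-\phi(p)-|\omega|^2}.$$
For $\sigma\ge1/|a|$ this is immediate. For $|\omega|\le2/|a|$, subtract the pole. In the remaining case, use the mean value theorem on the segment from $s$ to $\omega$. Integrating in $y$, we get
$$|E_p(v)|\le C_A|v|^{-1}(1+|p||v|)^{-3}e^{\phi(\xi)-\phi(p)-|v|^2}.$$

By the Kelvin transform, a solution is $Ef=4|\xi|\int E_p(\xi-p)|p|f\,dp$. After conjugation by $e^\phi$, its kernel is at most $C_A|\xi|^2|v|^{-1}(1+|\xi||v|)^{-3}$. This is an integrable kernel at the scale of a cell, so Young's inequality proves the bound. ∎

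The next lemma removes an error while preserving the decay. The price is a source in $\mathcal C$.

**Lemma 6.** Let $V=0$ on $\Gamma$, and let $|V|+\ell|\nabla V|\le1$ on the layer and on the cap separately. There are $\gamma,C>0$, depending only on $\varepsilon$ and $r_1$, with the following property.

Suppose that $0\le\chi\le1$ vanishes off $\mathcal C$, and that $\mathcal C\cap\{\chi\ne1\}$ has measure at most $\gamma\ell^3$ in each cell. Then there is a linear map $T:f\mapsto(u,g)$, defined for $f$ vanishing off $\Sigma$, with $u\in H_0^1(D)$ and
$$(\mathcal L-V)u=f+\chi g,\qquad \|u\|_{1,2}+\|u\|_\infty+\|g\|_{3,\infty}\le C\|f\|_2. \tag{11}$$
On bounded sets, $T$ is continuous for weak $L^2(D)$ convergence.

*Local version.* Suppose that $f$ is supported in $\{z\ge-1,\ r\le r_1\}$, and require (11) only for $r<r_1/2$. Then the hypothesis on $\chi$ is needed only in the layer, and $\gamma,C$ are absolute.

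*Proof.* Choose a cutoff $\eta_0$ equal to $1$ near $\Sigma$ and supported in $\{z\ge-2\}\cup\{r\ge r_1/4\}$. Put $A=16r_1^{-2}$. In the local version, take $\eta_0=1$ near $\{z\ge-1\}$, supported in $\{z\ge-2\}$, and put $A=2$.

Let $u_1=\eta_0\mathcal G_Df$ and $f_1=f-\mathcal Lu_1$. By (9) and interior regularity, $\|f_1\|_{1,2}\le C\|f\|_2$. Also $f_1=0$ for $z<-A$.

Choose $\eta=1$ on $\Gamma$, supported in $\{z\le1,\ r\le2r_1\}$. Put
$$u_2=\eta\,\mathcal V\,\eta\,E\,\eta\,(\mathcal V')^{-1}\eta f_1.$$
Then $\mathcal Lu_2=f_1$ on $\Gamma$. Lemma 5 and interior regularity give $\|u_2\|_{3,2}\le C\|f\|_2$.

The remainder $f_2=f-(\mathcal L-V)(u_1+u_2)$ therefore vanishes on $\Gamma$. It satisfies $\|f_2\|_{1,2}\le C\|f\|_2$ on the layer and on the cap separately. Hence $\|f_2\|_6\le C\|f\|_2$.

Let $-g$ be a mollification of $f_2$ at scale $\sigma\ell$, formed with a partition of unity. Then $\|g\|_{3,\infty}\le C_\sigma\|f\|_2$. Use the $H^1$ bound away from the interfaces, and Hölder's inequality near them and on $\{\chi\ne1\}$. This gives
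$$\|f_2+\chi g\|_2\le C(\sigma^{1/3}+\gamma^{1/3})\|f\|_2\le\tfrac12\|f\|_2$$
for small $\sigma,\gamma$. Repeat the construction with $f_2+\chi g$ and sum. The $L^\infty$ bound follows from the local maximum estimate.

In the local version, restrict the remainder to the layer at each step. All constants are then absolute. Weak continuity holds because the kernels have uniformly summable tails and the series converge in norm. ∎

## 5. An exact solution with a potential

The function
$$h_*=\frac{c_\theta}r\operatorname{Re}\int_{-\pi}^{\pi}\exp\Big(-\frac{(t+i\rho\cos\varphi)^2}{r^4}\Big)d\varphi$$
is the Kelvin transform of an entire harmonic function, and $|h_*|\le Ce^\phi/r$. Thus $h_0=\mathcal Vh_*$ solves $\mathcal Lh_0=0$. Laplace's method at $\varphi=0,\pi$ gives, for $\theta/2\le\alpha\le2\theta$,
$$h_0=\operatorname{Re}\big(a(\alpha)e^{\zeta(x+iz)}\big)+O_\theta(r^2e^\phi). \tag{12}$$
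Here $a$ is smooth, and we choose $c_\theta$ so that $|a(\alpha)|^2=\sin\theta/\sin\alpha$.

**Proposition 7.** There are $\varepsilon,r_1,r_2$ and functions $H\in H^1_0(D)$, $V$, $\chi$ with the following properties, for some $c,C>0$.

1. $\mathcal LH=VH$, and $\|H\|_{1,2}$ is finite on $\Sigma$. On $\Gamma\cap\{r<r_1/2\}$, we have $|H-h_0|\le e^\phi/10$.
2. $V=0$ on $\Gamma$, and $c\le V\le C$ on $\mathcal C$.
3. A map $T$ as in Lemma 6 exists for $V$ and $\chi$, and $|\chi/H|\le C/w$.
4. In the layer, $\chi$ and $V-V^0$ vanish unless $c\le z\le\beta-c$, and
$$|V-V^0|+\ell|\nabla(V-V^0)|\le\varepsilon^{15},\qquad \ell|\nabla(\chi/H)|\le C/w.$$

*Proof.* **Step 1: near the vertex.** Use Lemma 4 with $a_0=a(\theta)$. Let $m_j$ be an integer nearest to the value of $q\rho/\ell$ at the centre of $\mathcal I_j$. Define
$$H_{\rm app}=F+\sum_jF_j\cos(m_j\vartheta)\quad(z\ge0),\qquad H_{\rm app}=h_0\quad(z\le-1),$$
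and interpolate between $F$ and $h_0$ by a cutoff in $z$. By (7) and (12), the error $f=(\mathcal L-V^0)H_{\rm app}$ is $O(\varepsilon^{20}w)$ for $r<r_1$, if $r_1$ is small enough.

In a bounded interval, the set where $|A+B\cos y|<\sigma^2(|A|+|B|)$ has length $O(\sigma)$. Together with Lemma 4(c), this provides a cutoff $\chi_0$ admissible in the local version of Lemma 6. It satisfies $\ell|\nabla\chi_0|\le C\varepsilon^{-2}$, and on its support
$$|H_{\rm app}|\ge c\varepsilon^2w,\qquad c\le z\le\beta-c.$$
These constants are absolute.

Take $(u,g)=T(-f)$, and put $H=H_{\rm app}+u$ and $V=V^0+\chi_0g/H$. For $r<r_1/3$, interior estimates give $|u|+\ell|\nabla u|\le C\varepsilon^{20}w$ on $\Gamma\cup\operatorname{supp}\chi_0$. Hence, for these $r$,
$$\mathcal LH=VH,\qquad |V-V^0|+\ell|\nabla(V-V^0)|\le C\varepsilon^{16}.$$
Now fix a small $\varepsilon$, and replace $r_1$ by $r_1/4$.

We record one further property. For every $\gamma>0$ there is $c_\gamma>0$ such that the part of the layer where $|H|<c_\gamma w$ has measure at most $\gamma\ell^3$ in each cell. Otherwise, rescale a sequence of enlarged cells and pass to a limit. The limit solves a Schrödinger equation with bounded potential on a connected open set. It is nonzero, by the lower bound on $\operatorname{supp}\chi_0$, but it vanishes on a set of positive measure. This contradicts strong unique continuation.

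**Step 2: entering the cap.** Put $V=\ell^2/2$ in the cap, where the equation becomes $(\Delta+\frac12)H=0$. Take $\gamma$ from Lemma 6; it is independent of $r_2$. Fix $s\ll r_1$ so that the shells $|r-r_1|<5s$ and $r_2-s<r<r_2$ occupy at most $\gamma\ell^3/4$ of each cell.

We use the Runge argument of Lax and Malgrange. Let
$$O=D\cap\{r_1-3s<r<r_1-s/2\},\qquad O'=D\cap\{r_1-4s<r<r_1+6s\}.$$
The Dirichlet operator $\mathcal P=\Delta+1-\ell^{-2}V$ is invertible on the small set $O'$. Consider its solutions with sources in the two collars $r<r_1-3s$ and $r>r_1+5s$.

If $\varphi\in L^2(O)$ is orthogonal to all of them, then $\mathcal P^{-1}\varphi$ vanishes in both collars. By unique continuation it vanishes off $\overline O$, and Green's formula gives $\int\varphi H=0$. So these solutions approximate $H$ in $L^2(O)$.

Glue one of them to $H$ in $r_1-2s<r<r_1-s$. We obtain a function $\widetilde H$ on $D\cap\{r<r_1+5s\}$ that vanishes on $\partial D$. Its error $(\mathcal L-V)\widetilde H$ is supported in the gluing shell. By Caccioppoli's inequality, this error is as small as we wish in $L^2$.

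**Step 3: closing the cap.** Let $\nu\to\infty$ through values for which the Legendre function satisfies $P_\nu(\cos\alpha_1)=0$. Let $j(r)$ be the multiple of $r^{-1/2}J_{\nu+1/2}(r/\sqrt2)$ with $j(r_1+2s)=1$. Let $r_2=O(\nu)$ be its first positive zero. For some $c>0$,
$$j+|j'|\le e^{-c\nu}\ \text{ on }[r_1,r_1+s],\qquad j\ge e^{c\nu}\ \text{ on }[r_1+3s,r_2-s].$$
Indeed, $j$ behaves like a multiple of $r^\nu$ for bounded $r$ and increases up to the turning point, after which $rj$ is concave. By the classical asymptotics of $P_\nu$ and its derivative, the set
$$\mathcal E_\nu=\{\alpha\le\alpha_1:|P_\nu(\cos\alpha)|<e^{-c\nu/2}\}$$
has exponentially small length.

Put $H_1=\psi_1(r)\widetilde H+\psi_2(r)j(r)P_\nu(\cos\alpha)$. Here $\psi_1$ falls from $1$ to $0$ on $[r_1+3s,r_1+4s]$, and $\psi_2$ rises from $0$ to $1$ on $[r_1,r_1+s]$. Then $H_1\in H_0^1(D)$.

In the cap, let $\chi$ be the indicator of $\{r_1+3s<r<r_2-s,\ \alpha\notin\mathcal E_\nu\}$. On this set $|H_1|\ge e^{c\nu/3}$ for large $\nu$. In the layer, take a fixed cutoff $\chi$ with $\ell|\nabla\chi|$ bounded, supported where
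$$r<r_1-3s,\qquad |H|\ge c'w,\qquad c'\le z\le\beta-c'.$$
By the last part of Step 1, we can choose it so that $\chi$ is admissible in Lemma 6 for large $\nu$.

The function $f_*=[\mathcal L,\psi_1]\widetilde H$ is bounded and independent of $\nu$. Write $(\mathcal L-V)H_1=\chi f_*+f$. Choosing first $\widetilde H$ and then $\nu$, we make $\|f\|_2$ arbitrarily small. With $(u,g)=T(-f)$, replace $H$ and $V$ by
$$H_1+u\qquad\text{and}\qquad V+\frac{\chi(f_*+g)}{H_1+u}.$$
The equation is now exact.

The constant in (11) is independent of $r_2$. So the change in $V$ is arbitrarily small in supremum norm. By interior estimates, so is $\ell$ times its gradient in the layer. The map $T$ persists for the new potential by a Neumann series. All four properties follow. ∎

## 6. Replacing the potential by needles

Fix the objects of Proposition 7; constants may now depend on them. We choose three small parameters $\mu,\kappa,a$, in that order. Let
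$$\mathcal B=\{f:\ f=0\text{ off }\Sigma,\ \|f\|_2\le\mu\}.$$
For $f\in\mathcal B$, put $(u,g)=T(-f)$ and $U=H+u$. By the local maximum estimate and Meyers' estimate, $\|U\|_\infty+\|U\|_{1,p}\le C$ on $\mathcal C$ for some $p>2$.

**Smoothing.** Mollify $V$ on $\mathcal C$ at a small multiple of the scale $\ell$. In the layer, away from the cap, only $V-V^0$ needs to be mollified. Then multiply by a smooth cutoff that equals $1$ on $\mathcal C$ outside thin neighbourhoods of $\partial\mathcal C$ and of the axis. We require that this cutoff:

- vanishes on $\Gamma$, and near the axis in the cap;
- is a nondecreasing function of $z$ for $r<r_1/2$;
- is, near the wall and the outer boundary of the cap, a nonincreasing function of $r$ that vanishes for $r\ge3r_1/4$.

Call the result $V^\sharp$. Delete slightly larger neighbourhoods from the support of $\chi/H$, and mollify to obtain a function $Q$. We can arrange that
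$$\|(V^\sharp-V)w\|_1+\|(QH-\chi)w\|_1\le\mu^2.$$
Moreover, $|Q|\le C/w$, we have $V^\sharp\ge c$ on $\operatorname{supp}Q$, and $\ell|\nabla Q|\le C/w$ for $r<r_1/2$. These constants do not depend on $\mu$.

Put $W=\ell^{-2}(V^\sharp+Qg)$. For small $\mu$, (5), (7) and Proposition 7 give
$$0\le\ell^2W\le C,\qquad \ell^2W\ge c\ \text{ on }\operatorname{supp}Q,\qquad \ell\partial_tW\le-cW\ \text{ for }r<r_1/2. \tag{13}$$
Also $\partial_tW<0$ at every point of $\partial D$ where $W>0$. The scaled derivatives of $\ell^2W$ up to order three are bounded by $C_\mu$. On $\operatorname{supp}W$ we have $\ell\asymp\rho^3$, with constants depending on $\mu$. Finally,
$$\mathcal LU=\ell^2WU-f+e,\qquad e=(\chi-QH)g-Qgu-(V^\sharp-V)U,$$
and $\|e\|_1\le C\mu^2$.

**The needles.** In the punctured horizontal plane, choose disjoint discs $B(p_i,a_i)$ with $c_a|p_i|^3\le a_i\le a|p_i|^3$. They are to cover all but a fraction $O(a)$ of the projection of each cell meeting $\operatorname{supp}W$. To obtain them, divide the relevant region into dyadic squares of side comparable to $a\rho^3$, and repeat one finite disc packing in each square.

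Let $G\ge0$ vanish outside the discs. In $B(p_i,a_i)$, let it be the radial solution of
$$\Delta G=1-\pi a_i^2\varphi_i,\qquad G=|\nabla G|=0\ \text{ on }\partial B(p_i,a_i).$$
Here $\varphi_i$ is a standard radial mollifier supported in a small concentric disc, the *core*. Outside the core, at distance $\varrho$ from $p_i$,
$$G=\frac{a_i^2}2\log\frac{a_i}\varrho-\frac{a_i^2-\varrho^2}4. \tag{14}$$
Choose the core so that $G=|p_i|^6/\kappa$ on its edge. Regard $G$ as independent of $t$, and define
$$\omega=1-WG,\qquad \Omega_f=\{P\in D:\omega(P)>0\}.$$

**The set $\Omega_f$ is Lipschitz.** At zeros of $\omega$ with $r<r_1/2$, (13) gives
$$\ell\partial_t\omega\ge c,\qquad \ell|\nabla\omega|\le C_{\mu,\kappa,a}.$$
By (8), the defining function of the wall satisfies bounds of the same kind. So motion in any direction from a fixed cone around the vertical preserves $\Omega_f$ in this region. Thus $\Omega_f$ is locally the region above a Lipschitz graph, including at the vertex. The same argument applies at the other zeros of $\omega$ on $\partial D$.

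It remains to ensure that $\nabla\omega\ne0$ at interior zeros with $r\ge r_1/2$. On $\operatorname{supp}Q$, a zero has $G\asymp_\mu|p_i|^6$. For small $\kappa$ it therefore lies outside the core. By (14), $\ell|\nabla G|/G\to\infty$ there as $a\to0$, while $\ell|\nabla W|/W\le C_\mu$. Hence $\nabla\omega\ne0$.

Off $\operatorname{supp}Q$, the function $WG$ is independent of $f$ and is smooth where positive. By Sard's theorem, multiplying $G$ by a constant arbitrarily close to $1$ makes $1$ a regular value. This does not affect the estimates below.

**The error.** Direct calculation gives $\mathcal L(\omega U)=-f+\mathcal R$, where
$$\begin{aligned}\mathcal R={}&\omega e+\ell^2WU(1-\Delta G)+WG(f-\ell^2WU)\\&-2\ell^2\nabla G\cdot\nabla(WU)-\ell^2G(U\Delta W+2\nabla W\cdot\nabla U).\end{aligned}$$
This is supported in $\overline{\mathcal C}$. We estimate it on $\Omega_f$, where $0<\omega\le1$.

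A core meets $\Omega_f$ only where $\ell^2W\le C_\mu\kappa$. So the second term has $\|\cdot\|_1$-norm at most $C_\mu(\kappa+a)$. The averaged $L^2$ norm of $\ell^{-2}G$ on a cell is $O_\mu(a^2)$. The averaged $L^{p'}$ norm of $\ell^{-1}\nabla G$ is $O_\mu(a)$, because the conjugate exponent $p'$ is less than $2$. By Hölder's inequality,
$$\|\mathcal R\,1_{\Omega_f}\|_1\le C\mu^2+C_\mu(\kappa+a)\le C\mu^2$$
for small $\kappa$ and $a$, uniformly in $f\in\mathcal B$.

**The fixed point.** Let $y_f=-\mathcal G_{\Omega_f}\mathcal R$, extended by zero. Fix a cutoff $\eta_1$ on $D$ that vanishes off $\Sigma$ and equals $1$ where $z\ge-1/2$ or $r\ge3r_1/4$. Then
$$h_f=\omega U+\eta_1y_f\in H^1_0(\Omega_f),\qquad \mathcal Lh_f=-f+\mathcal N(f)\ \text{ in }\Omega_f,$$
where
$$\mathcal N(f)=(\Lambda^2+\ell^2)\eta_1y_f+\ell^2[\Delta,\eta_1]y_f.$$
By (9) and interior estimates on $\operatorname{supp}\nabla\eta_1$, we have $\|\mathcal N(f)\|_2\le C\mu^2$, with $C$ independent of $\mu$. For small $\mu$, therefore, $\mathcal N$ maps $\mathcal B$ into itself.

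The set $\mathcal B$ is convex, and it is compact and metrizable in the weak topology of $L^2(D)$. To check continuity, let $f_k\rightharpoonup f$. Then $U_k\rightharpoonup U$ in $H^1$, and $g_k\to g$ in $C^2$ away from the vertex. Thus $\omega_k\to\omega$ locally uniformly and $\mathcal R_k\rightharpoonup\mathcal R$.

By (9), the $y_{f_k}$ are bounded in $\|\cdot\|_{1,2}$. Any weak limit solves the defining equation of $y_f$ in $\Omega_f$ and vanishes a.e. outside $\Omega_f$. Since $\Omega_f$ is Lipschitz, the limit belongs to $H^1_0(\Omega_f)$, and so it equals $y_f$. Hence $\mathcal N$ is weakly continuous.

The Schauder–Tychonoff theorem gives $f=\mathcal N(f)$. Let $\Omega$ be the component of $\Omega_f$ containing $\Gamma$. It is a bounded Lipschitz domain, and $h=h_f\in H^1_0(\Omega)$ satisfies $\Delta h+h=0$.

**The nodal area.** For $\theta/2<\alpha<3\theta/4$ and small $r$, we have $h=H+u$. By Proposition 7 and (12),
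$$\Big|e^{-\phi}h-|a(\alpha)|\cos\big(r^{-2}\sin2\alpha+\arg a(\alpha)\big)\Big|\le\tfrac12,\qquad |a(\alpha)|\ge1.$$
So $h\not\equiv0$. For each small $r$ and each $\vartheta$, it has at least $cr^{-2}$ zeros on this interval of $\alpha$.

The map $P\mapsto re^{i\vartheta}$ is Lipschitz on this region. By Eilenberg's inequality, for some $r_3>0$,
$$\mathcal H^2(Z(h))\ge c\int_0^{r_3}r^{-2}\,r\,dr=\infty.$$
This proves Theorem B. ∎
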